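# The homotopical dimension of strata of Abelian differentials and their orbit closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every component of a projectivized stratum of holomorphic Abelian differentials has homotopical dimension equal to its complex dimension, after passing to a finite manifold cover. The same holds for every projectivized affine invariant submanifold. The upper bound is the Andreotti–Frankel theorem for these spaces, which are not known to be affine. It implies a Lefschetz theorem at infinity, and that the boundary complex has reduced rational homology only in its top degree.

## 1. Introduction

### The problem and previous results

A smooth affine variety of complex dimension $d$ has the homotopy type of a CW complex of dimension at most $d$ [AF]. It is an open question whether projectivized strata of holomorphic differentials, or more generally projectivized $GL_2^+(\mathbb R)$-orbit closures, are affine [Mo, C1, C3]. Even the existence of complete curves in projectivized strata is open [Mu]. We settle the topological version of the question: do these spaces have the homotopical dimension that affineness would predict?

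To my knowledge, the best previous results are the following.

* Mondello [Mo] proved that a projectivized stratum of dimension $d$ in genus $g$ has Dolbeault cohomological dimension at most $g$. Hence its cohomology with coefficients in a flat vector bundle vanishes above degree $d+g$.
* The bound $d$ is known in the cases where affineness has been proved. These include Teichmüller curves, loci of torus covers, hyperelliptic components and the nonvarying strata in low genus (Looijenga–Mondello [LM], Chen [C1, C2]). Strata of infinite area are also affine [C2].
* Components of strata are connected at infinity (Boissy [Bo], Dozier–Grushevsky–Lee [DGL], Chen [C3]). The question of the higher homology of their boundary complexes is raised in [DGL, Remark 2].

Strata need not be aspherical [CHQY], so the problem is not one about their fundamental groups alone.

### Setting

Let $g,n\ge1$, and let $\mu=(m_1,\dots,m_n)$ be nonnegative integers with sum $2g-2$. Let $\mathcal H$ parametrize genus $g$ curves $X$ with a level 3 structure, distinct points $\Sigma=\{p_1,\dots,p_n\}$, and a holomorphic form $\omega$ with divisor $\sum m_ip_i$.

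The space $\mathcal H$ is a complex manifold with period coordinates in $H^1(X,\Sigma;\mathbb C)$. The quotient $\mathbb P\mathcal H=\mathcal H/\mathbb C^*$ is a smooth quasi-projective variety of dimension $2g-2+n$. The usual stratum is its orbifold quotient by the finite group $G_0=Sp_{2g}(\mathbb Z/3)\times\operatorname{Aut}(\mu)$.

A **linear manifold** is a connected smooth variety $Z$ with a finite morphism $\iota:Z\to\mathbb P\mathcal H$ satisfying two conditions:

* $\iota$ is an immersion;
* the cone over each local branch is, in period coordinates, an open subset of $V\otimes\mathbb C$ for a real subspace $V\subset H^1(X,\Sigma;\mathbb R)$.

We write $d=\dim_{\mathbb C}Z$, so that $\dim_{\mathbb R}V=d+1$. Throughout, $G$ is a finite group acting on $Z$ by automorphisms that cover elements of $G_0$.

Components of $\mathbb P\mathcal H$ are linear manifolds. By Eskin–Mirzakhani–Mohammadi [EMM], every $GL_2^+(\mathbb R)$-orbit closure is locally a finite union of subspaces $V\otimes\mathbb C$, and by Filip [F] it is algebraic. So every projectivized orbit closure, with its self-crossings separated by normalization, has the form $[Z/G]$. Strata of finite-area quadratic differentials are included through the orientation double cover.

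### Results

**Theorem A.** *Every linear manifold $Z$ has a $G$-invariant proper Morse function, bounded below, whose critical points all have index at most $d$. Hence $Z$ is $G$-homotopy equivalent to a $G$-CW complex of dimension at most $d$. In particular, $Z$ and $Z/G$ have the homotopy types of CW complexes of dimension at most $d$.*

**Theorem B.** *For every linear manifold $Z$ there is a map $(S^1)^d\to Z$ whose monodromy $\mathbb Z^d\to\operatorname{Mod}_{g,n}$ is injective. Consequently some covering space of $Z$ has nonzero rational homology in degree $d$. Thus $Z$ is not homotopy equivalent to a complex of dimension less than $d$.*

**Corollary C.** *Let $Z$ be a linear manifold and $\mathcal Z=[Z/G]$.*

1. *For every local system $L$ on $Z$, we have $H^i(Z;L)=0$ for $i>d$ and $H^i_c(Z;L)=0$ for $i<d$. The same holds on $\mathcal Z$ for local systems of $\mathbb Q$-vector spaces. For some such system, possibly of infinite rank, $H^d(\mathcal Z;L)\ne0$.*
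2. *Write $Z$ as the interior of a compact manifold $\widehat Z$ with boundary. The pair $(\widehat Z,\partial\widehat Z)$ is $(d-1)$-connected. So $Z$ has one end if $d\ge2$, and $\pi_1(\partial\widehat Z)\cong\pi_1(Z)$ if $d\ge3$.*
3. *Let $\overline{\mathcal Z}$ be a smooth proper Deligne–Mumford compactification with normal crossing boundary $D$. The restriction $H^i(\overline{\mathcal Z};\mathbb Q)\to H^i(D;\mathbb Q)$ is bijective for $i\le d-2$ and injective for $i=d-1$. The reduced rational homology of the boundary complex vanishes outside degree $d-1$.*

For every component of every stratum, the previous bound $3g-2+n$ is thus replaced by the exact value $2g-2+n$. Part 3 applies to the multi-scale compactification. We do not prove that strata are affine or Stein.

### The idea

Kudryavtseva [K] studies framed Morse functions $(f,\alpha)$ on a surface, using the flat metric $df^2+\alpha^2$. She keeps the closed form $\alpha$ fixed up to scale and moves only the critical values of $f$. The motion is then governed by a convex problem: projection to a permutohedron whose size is controlled by the distances between saddles.

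Similarly, we consider $e^{-i\theta}\omega=df+i\alpha$, where $f$ is now multivalued. When $\alpha$ is fixed, the area is *linear* in the periods of $df$. This removes the indefinite Hessian of the area, which is the source of the extra $g$ in [Mo].

Our exhaustion function is built from the support function of a generalized permutohedron, the base polytope of a matroid of saddle connections. It is a smoothing of Mondello's function with the exponent $2$ replaced by a large one. The large exponent makes it convex in the periods of $df$ for a suitable $\theta$. No theorem of [K] or [Mo] is used in the proofs.

## 2. An exhaustion that is convex along horospheres

Let $A(\omega)$ be the area, and let $\langle\ ,\ \rangle$ be the intersection form pulled back to $H^1(X,\Sigma;\mathbb R)$. For every angle $\theta$,
$$A(\omega)=\langle \operatorname{Re}e^{-i\theta}\omega,\operatorname{Im}e^{-i\theta}\omega\rangle .$$
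Define
$$L_\theta(\omega)=\{e^{i\theta}v:\ v\in H^1(X,\Sigma;\mathbb R),\ \langle v,\operatorname{Im}e^{-i\theta}\omega\rangle=0\}.$$
If $\xi\in L_\theta(\omega)$, the area is constant along the line $\omega+t\xi$. For a smooth function $u$, write
$$D^2u(\omega,\xi)=\frac{d^2}{dt^2}\Big|_{t=0}u(\omega+t\xi).$$
We regard functions on $\mathbb P\mathcal H$ as $\mathbb C^*$-invariant functions on $\mathcal H$.

**Theorem 2.1.** *There is a smooth, proper, $G_0$-invariant function $F:\mathbb P\mathcal H\to[0,\infty)$ with the following property. For every unit-area $\omega\in\mathcal H$ there is an angle $\theta$ such that $D^2F(\omega,\xi)>0$ for all nonzero $\xi\in L_\theta(\omega)$.*

Saddle connections have their endpoints in $\Sigma$ and no point of $\Sigma$ in their interior. We use these standard facts.

* Only finitely many saddle connections have length below a given bound.
* Each saddle connection persists under small deformations.
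* A family of saddle connections with disjoint interiors extends to a triangulation. It therefore has at most $E=6g-6+3n$ members.
* The unit-area surfaces with no saddle connection shorter than a given $\varepsilon>0$ form a compact set (Masur's criterion; see [KMS]).

### Essential homology classes

Let $\Lambda=H_1(X,\Sigma;\mathbb Z)$ and $z_c(\omega)=\int_c\omega$. Let $\|c\|_\omega$ be the least total length of a finite collection of oriented paths, with endpoints in $\Sigma$, that represents $c$. Tightening paths shows that this minimum is attained by saddle connections, and that only finitely many classes have norm below a given bound. Also $\|c\|_\omega\ge|z_c(\omega)|$.

Deforming a triangulation of $\omega_0$ affinely gives, for $\omega$ near $\omega_0$ and all $c$,
$$K(\omega)^{-1}\|c\|_{\omega_0}\le\|c\|_\omega\le K(\omega)\|c\|_{\omega_0},\qquad \lim_{\omega\to\omega_0}K(\omega)=1. \tag{1}$$

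Put $\mathcal C=(\Lambda\setminus\{0\})/\pm1$. A *basis* is a subset of $\mathcal C$ that gives a basis of $\Lambda\otimes\mathbb R$. Call $c\in\mathcal C$ *essential* at $\omega$ if it is not in the real span of the classes of strictly smaller norm.

**Lemma 2.2.** *Fix $\omega$.*

(a) *Each essential class $c$ is represented by a single saddle connection of length $\|c\|_\omega$. There are at most $E$ essential classes.*

(b) *There is $\lambda>1$ such that each inessential class $c$ lies in the span of the classes of norm at most $\|c\|_\omega/\lambda$.*

*Proof.* (a) A minimizing collection of two or more saddle connections expresses $c$ as a sum of classes of smaller norm. This proves the first claim.

Choose a minimizing saddle connection for each essential class. Suppose that two of them, $\gamma$ and $\gamma'$, meet at an interior point $x$. They cross transversally there. The point $x$ cuts $\gamma$ into segments $a,b$ and $\gamma'$ into segments $a',b'$. We may assume that $a'$ is a shortest one of these four.

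Consider the path that follows $a$ to $x$ and leaves along $a'$, and the path that follows $a'$ to $x$ and leaves along $b$. Their sum is homologous to $\gamma$. Each has endpoints in $\Sigma$ and length at most $|\gamma|$. Each also has a corner at the regular point $x$, so it can be strictly shortened. This contradicts the essentiality of $[\gamma]$.

The chosen saddle connections therefore have disjoint interiors, and there are at most $E$ of them.

(b) Fix a basis, and let $R$ bound the norms of its members. For classes of norm at least $2R$, the value $\lambda=2$ works. Only finitely many inessential classes remain, and each admits some $\lambda>1$ by definition. ∎

### The local construction

Set $q=E^2$ and define
$$w_c(\omega)=\left(\frac{A(\omega)}{\|c\|_\omega^2}\right)^{q},\qquad h(\omega)=\sup_{B\text{ a basis}}\ \sum_{c\in B}w_c(\omega).$$

To smooth $h$, fix for each $\delta>0$ a smooth probability density $k_\delta$ on $\mathbb R$ supported in $[1,1+\delta]$. Let $(\tau_c)_{c\in\mathcal C}$ be independent random variables with this density, and put
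$$h_\delta(\omega)=\mathbb E\Big[\sup_{B}\sum_{c\in B}\tau_c\,w_c(\omega)\Big].$$
The $\tau_c$ are identically distributed, so this does not depend on a marking of the surface. Both $h$ and $h_\delta$ are invariant under $\mathbb C^*$ and $G_0$, and
$$0<h\le h_\delta\le(1+\delta)h. \tag{2}$$

**Proposition 2.3.** *The function $h$ is continuous and proper on $\mathbb P\mathcal H$. For every $\omega_0\in\mathcal H$ there are a neighbourhood $U$, an angle $\theta$ and a number $\delta_0>0$ such that, for all $0<\delta\le\delta_0$, the function $h_\delta$ is smooth on $U$ and*
$$D^2h_\delta(\omega,\xi)>0\qquad(\omega\in U,\ 0\ne\xi\in L_\theta(\omega)).$$

*Proof.* Let $S$ be the set of essential classes at $\omega_0$, and let $\lambda$ be given by Lemma 2.2(b). Choose $U$ so small that the saddle connections representing $S$ persist on $U$. Then
$$\|c\|_\omega=|z_c(\omega)|\qquad(c\in S,\ \omega\in U).$$

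*Step 1: only $S$ matters.* Shrink $U$ and choose $\delta_0$ so that $(1+\delta_0)K(\omega)^{4q}<\lambda^{2q}$ on $U$.

Suppose a basis $B$ contains a class $c\notin S$. By Lemma 2.2(b), some $c'$ with $\|c'\|_{\omega_0}\le\|c\|_{\omega_0}/\lambda$ lies outside the span of $B\setminus\{c\}$. By (1), $w_{c'}>(1+\delta_0)w_c$ on $U$. Replacing $c$ by $c'$ therefore increases the weighted sum, for all weights $\tau$ in $[1,1+\delta_0]$.

Each replacement decreases the total $\omega_0$-norm of the basis, so the process terminates. On $U$, both suprema may thus be taken over the finitely many bases contained in $S$.

In particular $h$ is continuous. The class of a shortest saddle connection belongs to some basis. So $h\ge\operatorname{sys}^{-2q}$ on unit-area surfaces, where $\operatorname{sys}$ is the length of that saddle connection. By Masur's criterion, $h$ is proper.

*Step 2: smoothness.* For $y\in\mathbb R^S$ put $m(y)=\max_{B\subset S}\sum_{c\in B}y_c$. On $U$ we have $h_\delta=\Psi((w_c)_{c\in S})$, where
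$$\Psi(w)=\mathbb E\,m\big((\tau_cw_c)_{c\in S}\big)=\int m(y)\prod_{c\in S}k_\delta\!\left(\frac{y_c}{w_c}\right)\frac{dy_c}{w_c}.$$
The integral shows that $\Psi$ is smooth on $(0,\infty)^S$. The expectation shows that $\Psi$ is convex, and nondecreasing in each variable.

For a given $w$, some basis $B\subset S$ attains the maximum with probability $p>0$. Increasing one coordinate $w_c$, with $c\in B$, by $t>0$ then increases $\Psi$ by at least $pt$. Hence
$$\text{for every }w,\text{ the set }\{c\in S:\partial_c\Psi(w)>0\}\text{ contains a basis.} \tag{3}$$

*Step 3: the direction.* The directions perpendicular to the periods $z_c(\omega_0)$, $c\in S$, form at most $E$ points of $\mathbb R/\pi\mathbb Z$. Choose $\theta$ at distance at least $\pi/(2E)$ from all of them.

Let $\varphi_c(\omega)$ be the angle between $z_c(\omega)$ and $e^{i\theta}$. Then $|\cos\varphi_c(\omega_0)|\ge\sin(\pi/(2E))\ge1/E$. Since $q=E^2$, we can shrink $U$, independently of $\delta$, so that
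$$2(q+1)\cos^2\varphi_c(\omega)>1\qquad(c\in S,\ \omega\in U). \tag{4}$$

*Step 4: convexity.* Let $\xi=e^{i\theta}v\in L_\theta(\omega)$ be nonzero. Along $\omega+t\xi$ the area is constant, and
$$|z_c(\omega+t\xi)|^2=|z_c|^2+2t\,v(c)|z_c|\cos\varphi_c+t^2v(c)^2 .$$
Differentiating twice at $t=0$ gives
$$\ddot w_c=2q\,w_c\,\frac{v(c)^2}{|z_c|^2}\,\big(2(q+1)\cos^2\varphi_c-1\big).$$
By (4) this is nonnegative, and it is positive when $v(c)\neq0$. Now
$$D^2h_\delta(\omega,\xi)=\operatorname{Hess}\Psi(\dot w,\dot w)+\sum_{c\in S}\partial_c\Psi\cdot\ddot w_c .$$
Every term is nonnegative. The nonzero class $v$ cannot vanish on a basis, so by (3) some term is positive. ∎

### Proof of Theorem 2.1

Cover the unit-area locus by a locally finite family of compact subsets $K_a$. Choose them so that each lies in a neighbourhood given by Proposition 2.3, with angle $\theta_a$ and constant $\delta_{0,a}$.

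Fix a Riemannian metric on $\mathcal H$. Call $(\omega,\xi)$ a *test vector* if $|\xi|=1$ and, for some $a$, we have $\omega\in K_a$ and $\xi\in L_{\theta_a}(\omega)$. The test vectors over each set $\{h\le C\}$ form a compact set. It suffices to construct $F$ with $D^2F>0$ on all test vectors.

For each integer $j\ge0$ choose $0<\delta(j)\le1/(j+3)$ such that $\delta(j)\le\delta_{0,a}$ whenever $K_a$ meets $\{h\le j+3\}$. Put $f_j=h_{\delta(j)}$. Over $\{h<j+3\}$, this function is smooth, satisfies $h\le f_j\le h+1$ by (2), and has $D^2f_j>0$ on test vectors.

Choose a smooth $G_0$-invariant function $\rho_j:\mathbb P\mathcal H\to[0,1]$ that equals $1$ near $\{h\le j+2\}$ and is supported in $\{h<j+3\}$. Choose a smooth convex function $\chi:\mathbb R\to[0,\infty)$ that vanishes on $(-\infty,0]$ and has $\chi'>0$ on $(0,\infty)$. Set
$$u_j=\rho_j\cdot\chi(f_j-j).$$
Then $u_j$ is smooth, nonnegative, and supported in $\{j-1\le h<j+3\}$. On test vectors,
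$$D^2u_j\ge0\ \text{ where }h\le j+2,\qquad D^2u_j>0\ \text{ where }j<h\le j+2. \tag{5}$$

Put $C_0=1$. Given $C_j$, compactness and (5) allow us to choose $C_{j+1}>0$ so large that, over $\{j+2\le h\le j+3\}$,
$$C_{j+1}u_{j+1}\ge j\qquad\text{and}\qquad D^2(C_ju_j+C_{j+1}u_{j+1})>0\ \text{ on test vectors}.$$
The locally finite sum $F=\sum_jC_ju_j$ is smooth, invariant and proper.

Consider a test vector. Where $h\le2$, every summand has $D^2\ge0$, and $D^2u_0>0$. Where $j+2<h\le j+3$, the summands of index less than $j$ vanish nearby. Those of indices $j$ and $j+1$ together contribute positively, and the remaining ones contribute nonnegatively by (5). Thus $D^2F>0$. ∎

## 3. Proof of Theorem A

The function $f=F\circ\iota$ on $Z$ is smooth, proper, nonnegative and $G$-invariant.

Let $x$ be a critical point of $f$. Choose a unit-area form $\omega$ over $\iota(x)$, let $V$ describe the branch at $x$, and take $\theta$ from Theorem 2.1. A neighbourhood of $\omega$ in $V\otimes\mathbb C$ has a projection $\pi$ to $Z$ with $F=f\circ\pi$. Since $df_x=0$,
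$$D^2F(\omega,\xi)=\operatorname{Hess}_xf(d\pi\,\xi,\ d\pi\,\xi)\qquad(\xi\in V\otimes\mathbb C).$$

The space $L_\theta(\omega)\cap e^{i\theta}V$ is cut out of $e^{i\theta}V$ by one real linear equation, so its dimension is at least $d$. The left side of the identity is positive definite on this space. Thus $f$ satisfies:

$(*)$ *At every critical point, the Hessian has at least $d$ positive eigenvalues.*

Condition $(*)$ is an open condition on 2-jets. It is therefore preserved by small perturbations in the strong Whitney $C^2$ topology, as are properness and boundedness below. For a finite group, invariant Morse functions are dense among invariant smooth functions in this topology [Was, He]. So we may perturb $f$ to an invariant proper Morse function, bounded below, that satisfies $(*)$. Since $\dim_{\mathbb R}Z=2d$, all its indices are at most $d$.

By equivariant Morse theory [Was], $Z$ is built up to $G$-homotopy by attaching one piece $G\times_{G_x}D_x$ for each critical orbit. Here $D_x$ is the unit disc in the negative space of the Hessian. These discs have dimension at most $d$ and can be triangulated equivariantly. This gives the required $G$-CW complex, and its quotient is a CW model for $Z/G$. ∎

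## 4. Proof of Theorem B

We construct a sequence in $Z$ that degenerates at $d$ independent rates. We then show that the monodromy around its limit has rank $d$.

Below, $s\to\infty$ through positive integers, and we pass to subsequences freely. The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are independent of $s$.

### Step 1. A degenerating sequence

Let $M\subset\mathcal H$ be the cone over $\iota(Z)$. It is a closed analytic subset, and it is $GL_2^+(\mathbb R)$-invariant because the spaces $V\otimes\mathbb C$ are. Smillie and Weiss [SW] proved that every horocycle orbit closure in a stratum contains a horizontally periodic surface. Choose such a surface $\omega_0\in M$, and a branch $V\otimes\mathbb C$ of $M$ through it.

Let $\Gamma$ be the graph of horizontal saddle connections of $\omega_0$, with edge set $\mathcal E$. Its complement is a union of $N$ open cylinders. Choose an upward saddle connection across each cylinder. These cross curves and the edges of $\Gamma$ generate $\Lambda$.

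Let $R$ and $W$ be the image and kernel of the evaluation map $V\to\mathbb R^{\mathcal E}$. Put $\ell=\dim R$ and $k=\dim W$, so that
$$k+\ell=d+1.$$
Evaluation on the cross curves embeds $W$ in $\mathbb R^N$. Both $R$ and $W$ contain vectors with all coordinates positive, coming from $\operatorname{Re}\omega_0$ and $\operatorname{Im}\omega_0$ respectively.

Suppose $x\in V$ is positive on all edges and $y\in W$ is positive on all cross curves. Gluing parallelograms in the pattern of $\omega_0$ gives a surface with period class $x+iy$. Its edge lengths are given by $x$ and its cylinder heights by $y$. This defines a real-analytic map from a convex open subset of $V\times W$ to $\mathcal H$. It takes values in $M$ near $(\operatorname{Re}\omega_0,\operatorname{Im}\omega_0)$, and hence everywhere.

The cone $R\cap\mathbb R^{\mathcal E}_{\ge0}$ is pointed, polyhedral and $\ell$-dimensional. Choose $b_1,\dots,b_\ell$ in the relative interiors of the nonzero faces of a complete flag. Their supports strictly increase, and $b_\ell$ has full support. Choose $b'_1,\dots,b'_k\in W$ in the same way.

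Fix $0=\alpha_1<\alpha_2<\dots<\alpha_\ell$, with $\alpha_2,\dots,\alpha_\ell$ linearly independent over $\mathbb Q$. Let $(X_s,\omega_s)\in M$ be a surface as above whose edge lengths and heights are, respectively,
$$\sum_{i=1}^{\ell}e^{-\alpha_is}\,b_i\qquad\text{and}\qquad\sum_{j=1}^ke^{(k+1-j)s^2}\,b'_j .$$
Write $\Gamma_s$ for its horizontal graph. The sequence has two properties.

**(a)** All edge lengths and cylinder circumferences are $\gtrsim e^{-\alpha_\ell s}$ and $\lesssim1$. For each $i=1,\dots,\ell$, some edge has length $\asymp e^{-\alpha_is}$.

**(b)** All heights tend to infinity. For each $j=1,\dots,k$, some cylinder has height $\asymp e^{js^2}$.

### Step 2. A local model near the limit

We use stable reduction [ACG] and resolution of singularities. They give a smooth projective $d$-fold $\overline Y$, a simple normal crossing divisor $D\subset\overline Y$, and a proper surjection $\overline Y\setminus D\to Z$, such that the pulled-back family of pointed curves extends to a stable family over $\overline Y$.

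Lift the points $[\omega_s]$ to $\overline Y\setminus D$ and pass to a convergent subsequence. Choose a small polydisc $\Delta$ centred at the limit, with coordinates $t_1,\dots,t_d$ in which $D=\{t_1\cdots t_r=0\}$. Write $t(s)\to0$ for the sequence and $X_\infty$ for the central fibre.

Near a node $e$ of $X_\infty$, the family has an equation
$$uv=t^{a_e},\qquad 0\neq a_e\in\mathbb Z_{\ge0}^r .$$
The monodromy of $\nu\in\mathbb Z^r=\pi_1(\Delta\setminus D)$ is
$$\prod_e \mathrm{Tw}_e^{\,a_e\cdot\nu}, \tag{6}$$
where $\mathrm{Tw}_e$ is the Dehn twist about the vanishing cycle of $e$. By stability, these twists form a basis of a free abelian subgroup of $\operatorname{Mod}_{g,n}$. We will show that the vectors $a_e$ span a space of dimension $d$.

Extend the tautological line bundle algebraically to $\overline Y$, and let $\eta$ be a generator over $\Delta$. It is a meromorphic section of the relative dualizing sheaf. Its divisor is $\sum m_ip_i$ plus components lying over $D$.

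For each irreducible component $P$ of $X_\infty$ there is therefore a vector $\beta_P\in\mathbb Z^r$ with the following property. Near the non-nodal points of $P$, the form $t^{-\beta_P}\eta$ is holomorphic with divisor $\sum m_ip_i$.

Consider a node $e$ whose $u$-branch lies on $P$ and whose $v$-branch lies on $P'$. On the annuli $\{|u|,|v|\le\varepsilon_0\}$ in the smooth fibres, write
$$\eta=t^{\beta_P}\,u^{\kappa}\,\psi\,\frac{du}{u}. \tag{7}$$
Here $\kappa\in\mathbb Z$ is chosen so that the nowhere vanishing function $\psi$ has winding number zero.

Near $|u|=\varepsilon_0$, the function $\psi$ is a holomorphic unit, also at $t=0$. Near $|v|=\varepsilon_0$, it is a unit times $t^{\beta_{P'}-\beta_P-\kappa a_e}$. Since its winding number is zero, $\log|\psi|$ has the same mean on the two boundary circles. Therefore
$$\beta_{P'}-\beta_P=\kappa\,a_e. \tag{8}$$

By the maximum principle, $|\psi|\asymp1$ uniformly. The fibrewise logarithmic derivative $u\psi'/\psi$ is uniformly bounded on both boundary circles and has zero constant Laurent coefficient. Cauchy's estimates give $u\psi'/\psi=O(|u|+|v|)$ for $|u|,|v|\le\varepsilon_0/2$.

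Exchanging $u$ and $v$ if necessary, assume $\kappa\ge0$. Near a marked point $p_i=\{u=0\}$, formula (7) also holds, with $\kappa=m_i+1$ and $\psi$ a unit.

Fix $\varepsilon$ so small that $|u\psi'/\psi|<1/2$ on all *necks* $\{|u|,|v|<\varepsilon\}$ and on all *punctured discs* $\{0<|u|<\varepsilon\}$ about marked points. Their complement in $X_s\setminus\Sigma$ consists of one compact *thick piece* $X_s^P$ for each $P$. We *assign to $P$* the piece $X_s^P$, together with the necks and punctured discs whose boundary circle $|u|=\varepsilon$ lies on it.

Write $\omega_s=\lambda_s\eta_{t(s)}$ and put
$$\sigma_P=|\lambda_s\,t(s)^{\beta_P}|,\qquad T_e=-\log|t(s)^{a_e}| .$$
On a slight enlargement of $X_s^P$, the metric $\sigma_P^{-1}|\omega_s|$ converges to a smooth flat metric. By stability, $\pi_1(X_s^P)$ is nonabelian and injects into $\pi_1(X_s\setminus\Sigma)$.

### Step 3. Edge lengths are comparable to the scales $\sigma_P$

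**Lemma 4.1.** *Let $x\in X_s\setminus\Sigma$ lie in a region assigned to $P$.*

(i) *Some loop through $x$ of length $O(\sigma_P)$ is noncontractible in $X_s\setminus\Sigma$.*

(ii) *Every saddle connection through $x$ has length $\gtrsim\sigma_P$.*

*Proof.* On a thick piece, both claims follow from convergence of the rescaled metrics. In a neck or punctured disc, the circle $|u|=\text{const}$ proves (i), by (7).

For (ii), first consider a neck with $\kappa=0$. The saddle connection must reach an adjacent thick piece, and $\sigma_P=\sigma_{P'}$ by (8).

Now suppose $\kappa\ge1$. Put $\zeta=\log u$. Along a flat geodesic, $u^\kappa\psi\,\dot\zeta$ is constant, so
$$\ddot\zeta=-(\kappa+u\psi'/\psi)\,\dot\zeta^{\,2}.$$
If $\operatorname{Re}\dot\zeta=0$, this gives $\operatorname{Re}\ddot\zeta>0$. Hence every critical point of $|u|$ along the geodesic is a strict local minimum. In at least one direction from $x$, therefore, $|u|$ increases until it reaches $\varepsilon$. So the saddle connection meets $X_s^P$, and (ii) follows. ∎

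Let $x$ be the midpoint of an edge of $\Gamma_s$ of length $l$, and suppose $x$ lies in a region assigned to $P$. The adjacent cylinders have circumference at least $l$ and heights tending to infinity. So $x$ is the centre of an embedded open Euclidean disc of radius $l/2$ in $X_s\setminus\Sigma$.

A noncontractible loop through $x$ must leave this disc, so (i) gives $l\lesssim\sigma_P$. Part (ii) gives $l\gtrsim\sigma_P$. By (a), after passing to a subsequence there are components $P_1,\dots,P_\ell$ with $\sigma_{P_i}\asymp e^{-\alpha_is}$. Hence
$$-\log\big|t(s)^{\beta_{P_i}-\beta_{P_1}}\big|=\alpha_is+O(1)\qquad(2\le i\le\ell). \tag{9}$$

### Step 4. Cylinder heights control the numbers $T_e$

Each thick piece contains a Euclidean disc of radius $\asymp\sigma_P$, while all horizontal leaves have bounded length. So $\sigma_P=O(1)$ for every $P$, and the thick pieces have bounded diameter. Each thick piece meets $\Gamma_s$, because its nonabelian fundamental group prevents it from lying in a cylinder.

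Let $Q_s\subset X_s$ be the complement of the necks with $\kappa=0$. By (7), every point of $Q_s$ is within bounded distance of a thick piece, and hence of $\Gamma_s$. Conversely, every point of $\Gamma_s$ is within bounded distance of $\Sigma\subset Q_s$. Thus
$$\operatorname{dist}(\,\cdot\,,Q_s)=\operatorname{dist}(\,\cdot\,,\Gamma_s)+O(1). \tag{10}$$

Let $C$ be one of the horizontal cylinders, of height $H\to\infty$, and let $x$ lie on its middle circle. Then $\operatorname{dist}(x,\Gamma_s)=H/2$. By (10), $x$ lies in a neck with $\kappa=0$, at distance $\asymp H$ from the boundary of that neck. Let $e$ be its node and $P$ the component to which it is assigned.

By (7), this neck is uniformly bi-Lipschitz to a Euclidean cylinder of circumference $\sigma_P$ and height $\sigma_PT_e$. Hence $H\lesssim\sigma_PT_e$.

Join $x$ radially to the middle circle $|u|=|v|$ of the neck. This path and that circle stay at distance $\gtrsim H$ from $Q_s$. By (10) they avoid $\Gamma_s$, so they lie in $C$. The circle is at distance $\asymp\sigma_PT_e$ from $\Gamma_s$, which gives $\sigma_PT_e\lesssim H$.

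The circle is also noncontractible in $C$, so its length is at least the circumference of $C$. By (a), $e^{-\alpha_\ell s}\lesssim\sigma_P\lesssim1$. It follows that
$$\log T_e=\log H+O(s).$$
By (b), after passing to a subsequence there are nodes $e_1,\dots,e_k$ with
$$-\log|t(s)^{a_{e_j}}|=\exp\big(js^2+O(s)\big)\qquad(1\le j\le k). \tag{11}$$

### Step 5. Conclusion

Let $\mathcal A\subset\mathbb Q^r$ be the span of the vectors $a_e$. The dual graph of $X_\infty$ is connected, so (8) shows that $\mathcal A$ contains all differences $\beta_P-\beta_{P'}$. Consider the $\mathbb Q$-linear map
$$\mathcal A\longrightarrow\{\text{real sequences}\}/\{\text{bounded sequences}\},\qquad a\longmapsto\Big(-\sum_{i=1}^r a^{(i)}\log|t_i(s)|\Big)_s,$$
where $a^{(i)}$ are the coordinates of $a$.

Its image contains the $\ell-1$ sequences (9) and the $k$ sequences (11). These are linearly independent over $\mathbb Q$ modulo bounded sequences. Indeed, a combination involving (11) is dominated by its fastest term. A nontrivial rational combination of (9) alone is unbounded, by the choice of the $\alpha_i$.

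Therefore $\dim\mathcal A\ge k+\ell-1=d$. Since $r\le d$, we get $r=d$ and $\mathcal A=\mathbb Q^d$. By (6), the composite
$$\mathbb Z^d=\pi_1(\Delta\setminus D)\to\pi_1(Z)\to\operatorname{Mod}_{g,n}$$
is injective. As $\Delta\setminus D$ is homotopy equivalent to $(S^1)^d$, this gives the required torus.

Let $Z'\to Z$ be the cover corresponding to this subgroup $\mathbb Z^d$. The torus lifts to $Z'$. Composing the lift with the classifying map $Z'\to K(\mathbb Z^d,1)=(S^1)^d$ gives a homotopy equivalence of the torus. Hence $H_d(Z';\mathbb Q)\ne0$. This would be impossible if $Z$ were homotopy equivalent to a complex of dimension less than $d$. ∎

## 5. Proof of Corollary C

**(1)** By Theorem A, homology and cohomology of $Z$ with any local coefficients vanish above degree $d$. Poincaré duality gives $H^i_c(Z;L)\cong H_{2d-i}(Z;L)=0$ for $i<d$. For rational local systems on $\mathcal Z$, take $G$-invariants.

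For the nonvanishing, let $L$ be the direct image of $\mathbb Q$ under the orbifold covering $Z'\to\mathcal Z$ from Step 5. Then $H^d(\mathcal Z;L)=H^d(Z';\mathbb Q)\ne0$.

**(2)** Let $f$ be the Morse function of Theorem A and $c$ a regular value. The critical points of $-f$ have index at least $d$. So, up to homotopy, $Z$ is obtained from $\{f\ge c\}$ by attaching finitely many cells of dimension at least $d$.

Let $U\subset Z$ be a collar neighbourhood of infinity. Choose $c$ and a smaller collar $U'$ with $U'\subset\{f\ge c\}\subset U$. A map $(D^i,\partial D^i)\to(Z,U)$ can be homotoped as a map of pairs so that its boundary lies in $U'$. If $i<d$, it can then be compressed into $\{f\ge c\}\subset U$. Thus $(Z,U)$ is $(d-1)$-connected, which is the assertion.

**(3)** By (1), $H^i(\overline{\mathcal Z},D;\mathbb Q)=H^i_c(\mathcal Z;\mathbb Q)=0$ for $i<d$. The long exact sequence of the pair gives the first claim.

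The boundary complex $\Delta(D)$ has dimension at most $d-1$. By [CGP, Theorem 5.8],
$$\widetilde H_{i-1}(\Delta(D);\mathbb Q)\cong\operatorname{Gr}^W_{2d}H^{2d-i}(\mathcal Z;\mathbb Q).$$
By (1), the right side vanishes for $i<d$. ∎

**Remark.** Corollary C also recovers Harer's upper bound [Ha] for rational local systems $L$ on $\mathcal M_g$, $g\geq 2$. Every stratum of the projectivized Hodge bundle has dimension at least $2g-1$. By (1) and the exact sequences for compact supports, $H^i_c$ of the whole bundle with coefficients in $L$ vanishes for $i<2g-1$. The projective bundle formula gives the same for $\mathcal M_g$. By duality, $H_j(\mathcal M_g;L)=0$ for $j>(6g-6)-(2g-1)=4g-5$.
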